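\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, linkcolor=magenta, citecolor=black, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
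\newcommand{\cts}{\mathrm{cts}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Perf}{\mathrm{Perf}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\title[Algebraization of continuous $K$-theory classes]{Algebraization of Continuous $K$-Theory Classes \\ and the $p$-adic Variational Hodge Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the obstruction to algebraizing continuous $K$-theory classes on a projective flat $p$-adic scheme with smooth generic fiber lives in an invariant of the Chow motive of that fiber. Using the Beilinson fiber square, we deduce that, rationally, every continuous $K_0$-class is algebraic when this motive is built from surfaces, with no condition on the special fiber. As applications, we prove the $p$-adic variational Hodge conjecture of Fontaine--Messing and its semistable variant for rationally connected fourfolds, and in codimension two for rationally connected varieties of any dimension. Conversely, over a finite extension of $\Q_p$, algebraization forces the odd cohomology to have Hodge level at most one.
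\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a complete discretely valued field of mixed characteristic $(0,p)$, with ring of integers $\cO_F$ and perfect residue field $k$. Let $\cX$ be a projective flat $\cO_F$-scheme with smooth generic fiber $X$, and put $K^{\cts}(\cX) := \lim_n K(\cX/p^n)$. Bloch--Esnault--Kerz \cite{BEK14a} proposed to lift cycles from the special fiber in two steps, along the maps
\begin{equation}\label{eq:twosteps}
K_0(\cX)_\Q \longrightarrow K_0^{\cts}(\cX)_\Q \longrightarrow K_0(\cX_k)_\Q .
\end{equation}
Lifting along the second map is the \emph{deformation} problem. It has been solved in increasing generality:

\begin{enumerate}
\item by Bloch--Esnault--Kerz, in terms of the crystalline Chern character, for $\cX$ smooth, $F$ unramified, and $p$ large;
\item by Beilinson \cite{Bei14} and Antieau--Mathew--Morrow--Nikolaus \cite{AMMN22}, whose fiber square provides an obstruction class for every $\cX$ and identifies it for every smooth $\cX$; and
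\item by Binda--Lundemo--Merici--Park, who constructed a logarithmic version of this square \cite{BLMP24} and used it to identify the obstruction for semistable $\cX$ in terms of the Hyodo--Kato Chern character \cite{BLMP26}.
\end{enumerate}

Lifting along the first map is the \emph{algebraization} problem. It is what separates these results from the $p$-adic variational Hodge conjecture of Fontaine--Messing, and much less is known about it. Line bundles algebraize by Grothendieck's existence theorem, which underlies the $p$-adic Lefschetz $(1,1)$-theorems of Berthelot--Ogus \cite{BO83} and Yamashita \cite{Yam11}. L\"uders \cite{Lud19} proved an algebraization theorem for zero-cycles when $\cX$ is smooth. On the other hand, the analog of the first map over $\mathbb{C}[[t]]$ need not be surjective, already for surfaces \cite[Appendix B]{BEK14b}.

This paper treats the algebraization problem. Our approach has two parts:

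\begin{itemize}
\item[(a)] The group $\pi_0\cofib(K(\cX) \to K^{\cts}(\cX))_\Q$ depends only on $X$, and algebraic correspondences between \emph{generic} fibers act on it (Proposition \ref{prop:action}).
\item[(b)] If $X$ is a surface, then every continuous class is rationally algebraic, however singular the special fiber may be (Theorem \ref{thm:surfaces}). The Beilinson fiber square enters here.
\end{itemize}

\noindent Arbitrary reduction cannot be avoided in (b): even if $\cX$ is smooth, we have no control over the reduction of the surfaces to which (a) leads us.

We say that $X$ has \emph{motivic dimension at most two} if its rational Chow motive is a summand of a finite sum of Tate twists of motives of smooth projective varieties of dimension at most two. Combining (a) and (b), we obtain:

\begin{theorem}[Section \ref{sec:motivic}]\label{thm:gaga}
Let $\cX$ be a projective flat $\cO_F$-scheme whose generic fiber $X$ is smooth of motivic dimension at most two. Then the map
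\[K_0(\cX)_\Q \longrightarrow K_0^{\cts}(\cX)_\Q\]
is surjective. Consequently, there is an exact sequence
\[K_0(\cX)_\Q \longrightarrow K_0(\cX_k)_\Q \longrightarrow \bigoplus_r H^{2r}_{\dR}(X/F)/\Fil^r.\]
The hypothesis holds for all surfaces, all uniruled threefolds, and all rationally connected fourfolds.
\end{theorem}

For example, if $X$ is a Fano threefold, then the right-hand term vanishes, and every class on the special fiber of every projective flat model lifts rationally.

\subsection{The $p$-adic variational Hodge conjecture}
Suppose that $\cX$ is smooth or strictly semistable. The crystalline or Hyodo--Kato Chern character, followed by the comparison with de Rham cohomology, gives maps
\[\ch_r \colon K_0(\cX_k)_\Q \longrightarrow H^{2r}_{\dR}(X/F).\]
We call $x \in K_0(\cX_k)_\Q$ a \emph{Hodge class} if $\ch_r(x) \in \Fil^r$ for all $r$. The conjecture predicts that each $\ch_r(x)$ is then \emph{algebraic}, that is, a $\Q$-linear combination of classes of cycles on $X$. See \cite[Conjecture 1.2]{BEK14a} and \cite[Conjecture 1.3]{AMMN22} for the smooth case.

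\begin{theorem}[Section \ref{sec:fm}]\label{thm:fm}
Let $\cX$ be a smooth or strictly semistable projective $\cO_F$-scheme of relative dimension $d$, and let $x \in K_0(\cX_k)_\Q$ be a Hodge class. Assume that $X$ is rationally connected or, more generally, that its Chow group of zero-cycles over a universal domain is supported on a surface. Then:
\begin{enumerate}
\item the classes $\ch_2(x)$ and $\ch_{d-1}(x)$ are algebraic; and
\item if $d \le 4$, the class $x$ itself lifts to $K_0(\cX)_\Q$.
\end{enumerate}
\end{theorem}

In particular, the conjecture holds for all Fano fourfolds, for every $p$ and any ramification. Part (2) gives more than the conjecture asks for, as it lifts the class and not just its Chern character. Theorem \ref{thm:general} below is a version in every codimension and for arbitrary models. The geometric input is the decomposition of the diagonal of Bloch--Srinivas \cite{BS83}, and Theorem \ref{thm:fm} is a $p$-adic counterpart of the cases of the Hodge conjecture proved by them and by Conte--Murre \cite{CM78}.

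We do not prove the conjecture in general. Granting the generalized Hodge conjecture over $\mathbb{C}$, our method covers all cohomology groups of Hodge level at most two (Remark \ref{rem:ghc}). It does not apply to the middle cohomology of a fourfold with $p_g > 0$.

\subsection{A converse}
Some hypothesis on $X$ is needed in Theorem \ref{thm:gaga}:

\begin{theorem}[Section \ref{sec:converse}]\label{thm:converse}
Let $F$ be a finite extension of $\Q_p$, and let $\cX$ be a projective flat $\cO_F$-scheme with smooth generic fiber $X$. If $K_0(\cX)_\Q \to K_0^{\cts}(\cX)_\Q$ is surjective, then $H^b(X, \Omega^a_X) = 0$ whenever $a + b$ is odd and $|a-b| > 1$.
\end{theorem}

Thus algebraization holds for every model of a uniruled threefold, and fails for every model of a threefold with $p_g > 0$ over such a field.

\subsection{Outline}
Section \ref{sec:recollect} collects what we need on continuous $K$-theory and the Beilinson fiber square. In Section \ref{sec:defect} we construct the action of correspondences, and in Section \ref{sec:surfaces} we treat surfaces. Theorem \ref{thm:gaga} is deduced in Section \ref{sec:motivic} and Theorem \ref{thm:fm} in Section \ref{sec:fm}. Section \ref{sec:converse} contains the proof of Theorem \ref{thm:converse}.

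\section{Recollections on continuous $K$-theory}\label{sec:recollect}

We recall the results of \cite{AMMN22} in a form that is functorial for linear functors, and not only for maps of schemes.

\subsection{Conventions}
A \emph{variety} is a smooth projective equidimensional $F$-scheme. It need not be geometrically connected, so a variety over a finite extension of $F$ is also a variety over $F$. A \emph{model} of a variety $X$ is a projective flat $\cO_F$-scheme $\cX$ with generic fiber $X$, and we write $\cX_n := \cX/p^n$. Any two models are dominated by a third. A blow-up of a model is \emph{admissible} if its center is supported on the special fiber; it is again a model.

A \emph{correspondence} $\gamma \colon X \to Y$ is an element of $\CH^*(X \times Y)_\Q$. It acts by $\gamma_*(\alpha) = \pr_{2*}(\pr_1^*\alpha \cdot \gamma)$.

We use nonconnective $K$-theory. The relative $K$-groups of a nilpotent ideal in a $\Z/p^n$-algebra are $p$-primary torsion of bounded exponent \cite[Theorem A]{GH11}. In particular, $K_*(\cX_1)_\Q \cong K_*(\cX_k)_\Q$.

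\subsection{Linear categories}
Let $\cA$ be a small, idempotent complete, stable $\cO_F$-linear $\infty$-category. We put $\cA_n := \cA \otimes_{\cO_F} \cO_F/p^n$ and
\[K^{\cts}(\cA) := \lim_n K(\cA_n), \qquad D(\cA) := \pi_0\cofib(K(\cA) \to K^{\cts}(\cA))_\Q.\]
For $\cA = \Perf(\cX)$ with $\cX$ a model, we have $\cA_n = \Perf(\cX_n)$. We then write $D(\cX)$ and call it the \emph{algebraization defect}. There is an exact sequence
\begin{equation}\label{eq:defect}
K_0(\cX)_\Q \longrightarrow K_0^{\cts}(\cX)_\Q \xrightarrow{\ \delta\ } D(\cX).
\end{equation}
Limits and cofibers of additive invariants are additive. Hence a cofiber sequence $\Phi' \to \Phi \to \Phi''$ of $\cO_F$-linear functors gives the relation $D(\Phi) = D(\Phi') + D(\Phi'')$.

\subsection{Cyclic homology of the generic fiber}
For a variety $X$, the Hochschild--Kostant--Rosenberg theorem identifies $\HP_0(X/F)$ and $\HP_1(X/F)$ with the even and odd parts of $H^*_{\dR}(X) := H^*_{\dR}(X/F)$. This is compatible with pullbacks and products, and carries the trace map on $K_0(X)$ to the Chern character; see \cite{Wei97}. By Hodge-to-de Rham degeneration,
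\begin{equation}\label{eq:hc}
\HC_{-m}(X/F) \cong \bigoplus_{r} H^{2r+m-2}_{\dR}(X)/\Fil^r,
\end{equation}
and the canonical maps $\HP_1(X/F) \to \HC_{-1}(X/F) \to \HC_{-3}(X/F)$ are surjective. The following form of the Riemann--Roch theorem is well known.

\begin{lemma}\label{lem:rr}
For $G \in \Perf(X \times Y)$, the functor $\Phi_G := R\pr_{2*}(\pr_1^*(-) \otimes G)$ acts on periodic cyclic homology as the correspondence $\ch(G) \cdot \pr_1^*\td(X)$.
\end{lemma}

\begin{proof}
Only the effect of $R\pr_{2*}$ is in question. By the K\"unneth formula it is $\lambda \otimes \mathrm{id}$, where $\lambda \colon H^*_{\dR}(X) \to F$ is induced by $R\Gamma(X,-)$. Take $Y = X$. As $R\pr_{2*}\cO_\Delta = \cO_X$, the map $\lambda \otimes \mathrm{id}$ sends $\ch(\cO_\Delta) = [\Delta] \cdot \pr_1^*\td(X)^{-1}$ to $1$. By Poincar\'e duality, this forces $\lambda(\alpha) = \int_X \alpha \cdot \td(X)$.
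\end{proof}

\subsection{The Beilinson fiber sequence}
Let $\cX$ be a model of $X$. The Hochschild homology sheaves of $\cX/\cO_F$ are coherent. Hence $\HH(\cX/\cO_F)$ and $\HC(\cX/\cO_F)$ are bounded below, with homotopy groups finitely generated over $\cO_F$. In particular, they are $p$-complete.

\begin{proposition}[\cite{Bei14}, \cite{AMMN22}]\label{prop:beilinson}
There is an exact sequence
\[K_1(\cX_1)_\Q \to \HC_{-1}(X/F) \xrightarrow{\ \partial\ } K_0^{\cts}(\cX)_\Q \to K_0(\cX_1)_\Q \to \HC_{-2}(X/F),\]
natural for $\cO_F$-linear functors $\Perf(\cX) \to \Perf(\cY)$ between models.
\end{proposition}

\begin{proof}
We go through the construction to see the naturality. For $\cA = \Perf(\cX)$, consider the maps
\begin{align*}
\fib(K^{\cts}(\cA) \to K(\cA_1)) &\xrightarrow{(1)} \lim_n \fib(\TC(\cA_n;\Z_p) \to \TC(\cA_1;\Z_p)) \\
&\xleftarrow{(2)} \fib(\TC(\cA;\Z_p) \to \TC(\cA_1;\Z_p)) \\
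&\xleftarrow{(3)} \fib(\TC(\cA;\Z_p) \to \TC(\cA \otimes_{\mathbb{S}} \mathbb{F}_p;\Z_p)) \\
&\xrightarrow{(4)} \Sigma\HC(\cA/\cO_F)^\wedge_p .
\end{align*}
The map (4) comes from the square of \cite[Corollary 2.10]{AMMN22}, which is natural in the bounded below cyclotomic spectrum $\mathrm{THH}(\cA)$, and from the map $\mathrm{THH}(\cA) \otimes \Z \to \HH(\cA/\cO_F)$. So all four maps are natural for $\cO_F$-linear functors.

All terms satisfy Zariski descent, so we may check on affine opens that the maps are rational equivalences. For (1), this is the Dundas--Goodwillie--McCarthy theorem together with \cite[Theorem A]{GH11}. For (2), it is the $p$-adic continuity of $\TC$ \cite[Section 5]{CMM21}. For (3), it is \cite[Theorem C]{AMMN22}, and for (4) it is \cite[Theorem 2.12 and the proof of Proposition 4.10]{AMMN22}. Finally, as $\HC(\cX/\cO_F)$ is $p$-complete, the rationalization of the last term is $\Sigma\HC(X/F)$.
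\end{proof}

\subsection{The Chern character of a continuous class}
Since $\HH(\cX/\cO_F)$ is $p$-complete, the trace maps of the $\cX_n$ assemble to
\[K^{\cts}(\cX) \to \lim_n \HC^-(\cX_n/(\cO_F/p^n)) \simeq \HC^-(\cX/\cO_F) \to \HP(X/F).\]
On $\pi_0$ we obtain $\ch \colon K_0^{\cts}(\cX)_\Q \to \bigoplus_r H^{2r}_{\dR}(X)$. This map is natural for $\cO_F$-linear functors, and on $K_0(\cX)$ it is the usual Chern character of the generic fiber.

\begin{theorem}[{\cite[Theorem D]{AMMN22}, \cite[Theorem B]{BLMP26}}]\label{thm:deformation}
Let $\cX$ be a smooth or strictly semistable model. A class $x \in K_0(\cX_k)_\Q$ lifts to some $\xi \in K_0^{\cts}(\cX)_\Q$ if and only if it is a Hodge class. In this case, $\ch(\xi) = \ch(x)$.
\end{theorem}

The last assertion is the commutativity of the squares from which the first is deduced; see \cite[Section 4]{AMMN22} and \cite[Sections 4 and 5]{BLMP26}. There, the two Chern characters are compared up to a scalar in each degree. Taking for $\xi$ an ample line bundle shows that these scalars are $1$ in our normalization.

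\section{The algebraization defect as a motivic invariant}\label{sec:defect}

We now let correspondences act on $D$. We work directly with models. Efimov's description of continuous $K$-theory by nuclear modules \cite{Efi25} gives another reason to expect such an action, but we do not use it.

\subsection{Independence of the model}
Let $f \colon \cX' \to \cX$ be a map of models of $X$. It is proper and an isomorphism away from $\cX_1$. By pro-cdh descent \cite[Theorem A]{KST18}, the map
\[\{K_i(\cX, \cX_n)\}_n \longrightarrow \{K_i(\cX', \cX'_n)\}_n\]
of relative $K$-groups is a pro-isomorphism for all $i$. Passing to the limit, we see that $f^* \colon D(\cX) \to D(\cX')$ is an isomorphism. We write $D(X)$ for the common value.

\subsection{Kernels}
Let $\cX$ and $\cY$ be models of $X$ and $Y$. A \emph{kernel} is an object $\cG \in D^b_{\mathrm{coh}}(\cX \times_{\cO_F} \cY)$ of finite Tor-dimension over $\cY$. It defines an $\cO_F$-linear functor
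\[\Phi_\cG := R\pr_{2*}(\pr_1^*(-) \otimes \cG) \colon \Perf(\cX) \to \Perf(\cY).\]
We say that $\cG$ is \emph{good} if it is a coherent sheaf, flat over $\cY$, whose restriction $\cG_F$ to $X \times Y$ is locally free.

Every kernel is represented by a bounded complex of good ones. Indeed, resolve it by vector bundles, which are good since $\cX$ is flat. A sufficiently high syzygy is flat over $\cY$, and is locally free on the regular scheme $X \times Y$. From this one sees that the convolution of two kernels is a kernel; it induces the composite functor. Pullback along a map of models is given by a kernel, namely the structure sheaf of the graph.

\begin{lemma}\label{lem:extend}
After an admissible blow-up of $\cY$, any vector bundle on $X \times Y$ extends to a good kernel, and any short exact sequence of vector bundles extends to a short exact sequence of good kernels.
\end{lemma}

\begin{proof}
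Extend a surjection $G \to G''$ of vector bundles to a surjection of coherent sheaves on $\cX \times \cY$. Both sheaves are flat over the open subscheme $Y \subset \cY$. By Raynaud--Gruson \cite[I, Th\'eor\`eme 5.2.2]{RG71}, their strict transforms under a suitable admissible blow-up of $\cY$ are flat. The map between the strict transforms is still surjective, so its kernel is flat as well.
\end{proof}

The extension is not unique. The next lemma shows that $D$ does not see the ambiguity.

\begin{lemma}\label{lem:torsion}
Let $\cT$ be a kernel which is a coherent sheaf killed by $p^m$. Then $D(\Phi_\cT) = 0$.
\end{lemma}

\begin{proof}
View $\cT$ as a sheaf on $\cX_m \times \cY$. The formula defining $\Phi_\cT$ then gives an $\cO_F$-linear functor $\Perf(\cX_m) \to \Perf(\cY)$. By the projection formula, $\Phi_\cT$ factors through it. So it suffices to show that $D(\Perf(\cX_m)) = 0$.

Put $\Lambda := \Z/p^m$ and $\Lambda_n := \Lambda \otimes^L_\Z \Z/p^n$, so that $\Perf(\cX_m)_n = \Perf(\cX_m \otimes^L_\Lambda \Lambda_n)$. Let $n \ge m$. Then $\Lambda \to \Lambda_n$ is split by the map to $\pi_0\Lambda_n = \Lambda$. Write $\Z/p^n = \Z \otimes^L_{\Z[t]} \Z$, where $t$ maps to $p^n$ and to $0$. The map $\Z/p^{n+m} \to \Z/p^n$ is induced by $t \mapsto p^mt$. Over $\Lambda$ this is $t \mapsto 0$, so $\Lambda_{n+m} \to \Lambda_n$ factors through $\Lambda$. Thus the maps
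\[K_i(\cX_m) \to K_i(\cX_m \otimes^L_\Lambda \Lambda_n)\]
are injective with pro-zero cokernel. Hence $K(\cX_m) \to K^{\cts}(\Perf(\cX_m))$ is an equivalence.
\end{proof}

\begin{proposition}\label{prop:action}
There are unique homomorphisms
\[K_0(X \times Y) \to \mathrm{Hom}(D(X), D(Y)), \qquad G \mapsto G_*,\]
such that $[\cG_F]_* = D(\Phi_\cG)$ for all models $\cX, \cY$ and all kernels $\cG$. They respect convolution and identities.
\end{proposition}

\begin{proof}
First fix $\cX$. For a vector bundle $G$ on $X \times Y$, choose a good extension $\cG$ by Lemma \ref{lem:extend} and put $G_* := D(\Phi_\cG)$. Pulling $\cG$ back along a map of models $\cY' \to \cY$ does not change this map. To compare two good extensions $\cG$ and $\cG'$, we may therefore assume that they live on the same $\cX \times \cY$. Both are $p$-torsion free, so multiplication by a large power of $p$ on $G$ extends to an injection $\cG \to \cG'$. Its cokernel is as in Lemma \ref{lem:torsion}, and additivity gives $D(\Phi_\cG) = D(\Phi_{\cG'})$.

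By the second part of Lemma \ref{lem:extend}, $G \mapsto G_*$ factors through $K_0(X \times Y)$. Since every kernel is a bounded complex of good ones, $[\cG_F]_* = D(\Phi_\cG)$ holds for all kernels with source $\cX$.

Let $f \colon \cX' \to \cX$ be a map of models and $\cG'$ a kernel on $\cX' \times \cY$. Then $\Phi_{\cG'} \circ f^*$ is given by a kernel with the same generic fiber as $\cG'$. So the construction does not depend on $\cX$. The last claim follows by extending two given classes successively, and convolving the extensions.
\end{proof}

For a correspondence $\gamma \colon X \to Y$, let $G(\gamma) \in K_0(X \times Y)_\Q$ be the class with $\ch(G(\gamma)) \cdot \pr_1^*\td(X) = \gamma$ in the rational Chow ring. By Grothendieck--Riemann--Roch, $\gamma \mapsto G(\gamma)$ respects composition and identities. We write $\gamma_* := G(\gamma)_* \colon D(X) \to D(Y)$. In this way $D$ becomes a functor on Chow motives.

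\begin{corollary}\label{cor:action}
Let $\gamma \colon X \to Y$ be a correspondence and let $\cX$ be a model of $X$.
\begin{enumerate}
\item For every $\xi \in K_0^{\cts}(\cX)_\Q$, there are a model $\cY$ of $Y$ and a class $\eta \in K_0^{\cts}(\cY)_\Q$ with $\delta(\eta) = \gamma_*\delta(\xi)$ and $\ch(\eta) = \gamma_*\ch(\xi)$.
\item The composite
\[\tau_X \colon H^{\mathrm{odd}}_{\dR}(X) \twoheadrightarrow \HC_{-1}(X/F) \xrightarrow{\ \partial\ } K_0^{\cts}(\cX)_\Q \xrightarrow{\ \delta\ } D(X)\]
does not depend on $\cX$, and $\tau_Y \circ \gamma_* = \gamma_* \circ \tau_X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $G(\gamma) = ([G] - [G'])/N$ for vector bundles $G$ and $G'$, and extend these to good kernels $\cG$ and $\cG'$ on some $\cX \times \cY$. For (1), take $\eta = (\Phi_\cG\xi - \Phi_{\cG'}\xi)/N$. Both claims then follow from Lemma \ref{lem:rr} and the naturality of $\ch$, $\partial$, and $\delta$ for linear functors.
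\end{proof}

\section{Algebraization for surfaces}\label{sec:surfaces}

In this section we prove:

\begin{theorem}\label{thm:surfaces}
If $\cX$ is a model of a variety $X$ of dimension at most two, then $K_0(\cX)_\Q \to K_0^{\cts}(\cX)_\Q$ is surjective.
\end{theorem}

\subsection{Rank and determinant}\label{subsec:det}
Let $\cX$ be any model. The $\cO_F$-modules $H^0(\cX_n, \cO)$ have finite length, and a function on $\cX_n$ is a unit if and only if it is one on $\cX_1$. So the tower $\{H^0(\cX_n, \cO^\times)\}_n$ is Mittag-Leffler. Together with Grothendieck's existence theorem, this gives
\[\Pic(\cX) \cong \lim_n \Pic(\cX_n).\]
We also have $H^0(\cX, \Z) \cong H^0(\cX_n, \Z)$. A class $\xi \in K_0^{\cts}(\cX)$ therefore has a rank in $H^0(\cX,\Z)$ and a determinant in $\Pic(\cX)$, extending the usual ones on $K_0(\cX)$. Both become trivial after subtracting a class from $K_0(\cX)$.

\begin{lemma}\label{lem:curves}
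Theorem \ref{thm:surfaces} holds if $\dim X \le 1$.
\end{lemma}

\begin{proof}
As $\dim \cX_n \le 1$, the Zariski descent spectral sequence shows that a class in $K_0(\cX_n)$ is determined by its rank and determinant. By \ref{subsec:det} and the Milnor sequence, it remains to see that $\lim^1_n K_1(\cX_n) = 0$. The same spectral sequence gives exact sequences
\[0 \to H^1(\cX_n, \cK_2) \to K_1(\cX_n) \to H^0(\cX_n, \cO^\times) \to 0.\]
The right-hand tower is Mittag-Leffler. For a nilpotent ideal $I$ in a local ring $R$, the map $K_2(R) \to K_2(R/I)$ is onto, because $K_1(R,I) = 1 + I$ injects into $K_1(R)$. Since $H^1$ is right exact here, the left-hand tower has surjective transition maps.
\end{proof}

\begin{lemma}\label{lem:points}
Let $\cX$ be a model of a surface. If $x \in K_0(\cX_k)$ has trivial rank and determinant, then a nonzero multiple of $x$ lifts to $K_0(\cX)$.
\end{lemma}

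\begin{proof}
Using transfers, we may replace $F$ by a finite unramified extension. We may also multiply $x$ by the class of a line bundle on $\cX$. So we may assume that $x = [E] - [E']$, where $E$ and $E'$ are globally generated bundles of rank $e \ge 2$ with isomorphic determinants.

The scheme $\cX_k$ has pure dimension two, and its non-Cohen--Macaulay locus $B$ is closed of dimension at most one. At any given point, the maps $s \colon \cO^{e-1} \to E$ which fail to be injective on the fiber form a subvariety of codimension two in the space of all maps. After a finite extension of $k$, we can therefore choose $s$ whose degeneracy scheme $Z$ is finite and disjoint from $B$. The ideal of maximal minors of $s$ then has depth two along $Z$. So the Hilbert--Burch complex
\[0 \to \cO^{e-1} \xrightarrow{\ s\ } E \to \det E\]
is a resolution of $\det E|_Z \cong \cO_Z$. Hence $[E] = (e-1) + [\det E] - [\cO_Z]$. Doing the same for $E'$, we get $x = [\cO_{Z'}] - [\cO_Z]$.

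It remains to lift the perfect complex $\cO_{Z,z}$ for each $z \in Z$. Trivialize $E$ near $z$ and lift the matrix of $s$ to an open neighborhood $U$ of $z$ in $\cX$. The degeneracy scheme $\widetilde{Z} \subset U$ of the lifted matrix is quasi-finite over $\cO_F$ at $z$. Since $\cO_F$ is henselian, the scheme $\mathrm{Spec}\, \cO_{\widetilde{Z},z}$ is finite over $\cO_F$, and is open and closed in $\widetilde{Z}$. Shrinking $U$, we may assume that it equals $\widetilde{Z}$. Then $\widetilde{Z}$ is closed in $\cX$. The Hilbert--Burch complex of the lifted matrix is acyclic on $U \setminus \widetilde{Z}$, so it extends by zero to a perfect complex on $\cX$. Its derived restriction to $\cX_k$ is $\cO_{Z,z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
By Lemma \ref{lem:curves}, we may assume that $X$ is a surface. Let $\xi \in K_0^{\cts}(\cX)$. By \ref{subsec:det} and Lemma \ref{lem:points}, after subtracting a class from $K_0(\cX)_\Q$, we may assume that $\xi$ vanishes in $K_0(\cX_k)_\Q \cong K_0(\cX_1)_\Q$. By Proposition \ref{prop:beilinson}, $\xi$ then lies in the image of $\partial$. In view of \eqref{eq:defect}, it suffices to show that $\tau_X = 0$.

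Let $C \subset X$ be a smooth hyperplane section. The Gysin map $H^1_{\dR}(C) \to H^3_{\dR}(X)$ is surjective by the weak Lefschetz theorem. The inverse $H^3_{\dR}(X) \to H^1_{\dR}(X)$ of the Lefschetz isomorphism is induced by a correspondence over $\overline{F}$ \cite[Appendix to Section 2]{Kle68}, and hence by one over $F$, by averaging. Thus $H^{\mathrm{odd}}_{\dR}(X)$ is the sum of the images of $H^1_{\dR}(C)$ under two correspondences. We have $\tau_C = 0$ by Lemma \ref{lem:curves}, and so $\tau_X = 0$ by Corollary \ref{cor:action}(2).
\end{proof}

\section{Algebraization in motivic dimension two}\label{sec:motivic}

Let $\mathcal{I}$ denote the class of finite sums of correspondences that factor through a variety of dimension at most two. It is a two-sided ideal, stable under transposition. A variety $X$ has motivic dimension at most two if and only if $\Delta_X \in \mathcal{I}$. The terminology is adapted from Arapura \cite{Ara09}.

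\subsection{Decomposing the diagonal}
Fix an algebraically closed field $\Omega \supset F$ of infinite transcendence degree.

\begin{definition}[cf.\ \cite{Via13}]
We say that $\CH_i(X)$ has \emph{niveau at most two} if there are a smooth projective $\Omega$-scheme $S$ of dimension at most two and a correspondence inducing a surjection $\CH_0(S)_\Q \to \CH_i(X_\Omega)_\Q$.
\end{definition}

This holds if $\CH_i(X_\Omega)_\Q$ is finite-dimensional. For $i = 0$, it holds if $\CH_0(X_\Omega)_\Q$ is supported on a surface, and so for rationally connected varieties and uniruled threefolds. The next lemma is a form of the decomposition of the diagonal of Bloch--Srinivas \cite{BS83}, as generalized by Paranjape \cite{Par94} and Laterveer \cite{Lat98}.

\begin{lemma}\label{lem:diagonal}
Let $X$ be a variety of dimension $d$, let $0 \le s \le d$, and assume that $\CH_i(X)$ has niveau at most two for all $i < s$. Then there are a variety $T$ of dimension $d - s$, a morphism $j \colon T \to X$, and a cycle $\gamma \in \CH_d(T \times X)_\Q$ such that
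\begin{equation}\label{eq:diagonal}
\Delta_X \equiv \gamma \circ j^* \equiv j_* \circ \gamma^t \pmod{\mathcal{I}}.
\end{equation}
If $d \le 2s + 2$, then $X$ has motivic dimension at most two.
\end{lemma}

\begin{proof}
The second congruence is the transpose of the first. Let $L \subset \Omega$ be the algebraic closure of a finitely generated extension of $F$ over which the schemes $S_i$ and correspondences $\Gamma_i$ of the hypothesis are defined. We first construct $(T_i, j_i, \gamma_i)$ over $L$ by induction on $i \le s$, starting from $(X, \mathrm{id}, \Delta_X)$.

Let $L'$ be the function field of a component of $T_i$. It embeds into $\Omega$ over $L$. The restriction of $\gamma_i$ to $X_{L'}$ is an $i$-cycle, so over $\Omega$ it is the image under $\Gamma_i$ of a zero-cycle on $S_i$. By specialization and a norm argument, the same holds over $L'$. Spreading out these zero-cycles gives a correspondence $z \colon T_i \to S_i$ such that $\gamma_i - \Gamma_i \circ z$ vanishes over the generic points of $T_i$. This difference is therefore supported over a divisor of $T_i$. If $\iota \colon T_{i+1} \to T_i$ is a resolution of that divisor, the difference has the form $\gamma_{i+1} \circ \iota^*$. This completes the induction.

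Spreading out and specializing, we obtain the congruence over a finite extension $F'$ of $F$. Composing with pullback and pushforward along $X_{F'} \to X$, and dividing by $[F':F]$, gives it over $F$.

Finally, \eqref{eq:diagonal} yields $\Delta_X \equiv \gamma \circ (j^* \circ j_*) \circ \gamma^t$. The correspondence $j^* \circ j_*$ is the cycle $(j \times j)^*\Delta_X$, of dimension $d - 2s$ on $T \times T$. An irreducible cycle factors through a resolution of its support. So $j^* \circ j_* \in \mathcal{I}$ if $d - 2s \le 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaga}]
Write $\Delta_X = \sum_i \beta_i \circ \alpha_i$ with $\alpha_i \colon X \to S_i$ and $\dim S_i \le 2$. Let $\xi \in K_0^{\cts}(\cX)_\Q$. By Corollary \ref{cor:action}(1), $\alpha_{i*}\delta(\xi) = \delta(\eta_i)$ for a continuous class $\eta_i$ on some model of $S_i$. This vanishes by Theorem \ref{thm:surfaces}. Hence
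\[\delta(\xi) = \sum_i \beta_{i*}\alpha_{i*}\delta(\xi) = 0,\]
and $\xi$ comes from $K_0(\cX)_\Q$ by \eqref{eq:defect}. The exact sequence follows from Proposition \ref{prop:beilinson} and \eqref{eq:hc}. The last assertion is Lemma \ref{lem:diagonal} with $s = 1$.
\end{proof}

\section{The $p$-adic variational Hodge conjecture}\label{sec:fm}

In order to treat one degree at a time, we now pass to Chern characters.

\begin{definition}
A class in $H^{2r}_{\dR}(X)$ is \emph{continuous} if it is of the form $\ch_r(\xi)$ for some model $\cX$ of $X$ and some $\xi \in K_0^{\cts}(\cX)_\Q$. A class in $\bigoplus_r H^{2r}_{\dR}(X)$ is continuous if all its components are.
\end{definition}

Continuous classes form a $\Q$-vector space. They are preserved by correspondences: apply Corollary \ref{cor:action}(1) to each homogeneous component of the correspondence.

\begin{lemma}\label{lem:lowdegree}
Let $X$ be a variety of dimension $d$. Every continuous class in $H^{2r}_{\dR}(X)$ is algebraic if $r \in \{0, 1, d\}$.
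\end{lemma}

\begin{proof}
For $d \le 2$, this follows from Theorem \ref{thm:surfaces}. Let $d > 2$, assume that $X$ is connected, and let $\xi \in K_0^{\cts}(\cX)$. Choose a smooth complete intersection surface $S \subset X$. Its closure $\cS \subset \cX$ is a model of $S$. By Theorem \ref{thm:surfaces}, a nonzero multiple of $\xi|_\cS$ comes from $K_0(\cS)$. Therefore the equalities
\[\ch_0(\xi) = \mathrm{rank}(\xi), \qquad \ch_1(\xi) = c_1(\det(\xi)|_X)\]
hold after restriction to $S$. By the weak Lefschetz theorem, they hold on $X$.

For $r = d$, put $F' := H^0(X, \cO_X)$. Pushforward to $\mathrm{Spec}\, F'$ is an isomorphism $H^{2d}_{\dR}(X) \cong F'$. It sends $\ch_d(\xi)$ to a continuous class, hence to an element of $\Q$. So $\ch_d(\xi)$ is a rational multiple of the class of a closed point.
\end{proof}

\begin{theorem}\label{thm:general}
Let $X$ be a variety of dimension $d$, let $0 \le s \le d$, and assume that $\CH_i(X)$ has niveau at most two for all $i < s$. Then every continuous class in $H^{2r}_{\dR}(X)$ is algebraic if $r \le s + 1$ or $r \ge d - s$.
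\end{theorem}

\begin{proof}
Let $\alpha$ be such a class. By Theorem \ref{thm:surfaces}, correspondences in $\mathcal{I}$ send $\alpha$ to algebraic classes. By \eqref{eq:diagonal}, we thus have
\[\alpha \equiv j_*(\gamma^t_*\alpha) \equiv \gamma_*(j^*\alpha)\]
modulo algebraic classes. The classes $\gamma^t_*\alpha \in H^{2r-2s}_{\dR}(T)$ and $j^*\alpha \in H^{2r}_{\dR}(T)$ are continuous, and $\dim T = d - s$. By Lemma \ref{lem:lowdegree}, the first is algebraic if $r \le s+1$, and the second is algebraic if $r \ge d - s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fm}]
By Theorem \ref{thm:deformation}, the class $x$ lifts to some $\xi \in K_0^{\cts}(\cX)_\Q$ with $\ch(\xi) = \ch(x)$. Part (1) is then Theorem \ref{thm:general} with $s = 1$. If $d \le 4$, then $X$ has motivic dimension at most two by Lemma \ref{lem:diagonal}, so $\xi$ lifts to $K_0(\cX)_\Q$ by Theorem \ref{thm:gaga}.
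\end{proof}

In the smooth case, the result reads as follows in terms of cycles.

\begin{corollary}
Let $\cX$ be a smooth model of a variety $X$ as in Theorem \ref{thm:general}. Let $z \in \CH^r(\cX_k)_\Q$ be a cycle whose crystalline class lies in $\Fil^r H^{2r}_{\dR}(X)$. If $r \le s+1$ or $r \ge d-s$, then $z$ is homologically equivalent to the restriction of an element of $\CH^r(\cX)_\Q$. If $d \le 2s+2$, then $z$ is itself such a restriction.
\end{corollary}

\begin{proof}
The Chern character identifies rational $K_0$ with the rational Chow ring, for both $\cX$ and $\cX_k$, compatibly with restriction. So $z$ corresponds to a Hodge class, and we argue as above. Cycles on $X$ extend to $\cX$ by taking closures.
\end{proof}

\begin{remark}\label{rem:ghc}
The proof of Theorem \ref{thm:general} only uses \eqref{eq:diagonal} in cohomology. In the same way, continuous classes of degree $2r$ are algebraic whenever the identity of $H^{2r}_{\dR}(X)$ factors, by correspondences, through $H^2_{\dR}$ of some variety. As in Lemma \ref{lem:diagonal}, this condition may be checked after descending $X$ to a finitely generated field and embedding that field into $\mathbb{C}$.

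The generalized Hodge conjecture implies the condition as soon as $H^b(X,\Omega^a_X) = 0$ for $a + b = 2r$ and $|a-b| > 2$. For $r = d-1$, the condition follows from the Lefschetz standard conjecture for $X$. By Tankeev \cite{Tan11}, the $p$-adic variational Hodge conjecture and its semistable variant therefore hold for all threefolds which are not of general type. We do not know them for one-cycles on threefolds of general type.
\end{remark}

\section{An obstruction in odd cohomology}\label{sec:converse}

In this last section we prove Theorem \ref{thm:converse}. The argument adapts Griffiths' observation that the image of the Abel--Jacobi map is countable modulo the part that comes from curves.

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Since $k$ is finite, the admissible blow-ups $\cX'$ of $\cX$ form a countable directed system. Put
\[P := \colim_{\cX'} K_0(\cX')_\Q, \qquad W := \colim_{\cX'} K_0^{\cts}(\cX')_\Q.\]
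The groups $K_1(\cX'_1)$ are countable. By Proposition \ref{prop:beilinson}, the map $\partial \colon \HC_{-1}(X/F) \to W$ therefore has countable kernel. A perfect complex on $\cX'$ supported on the special fiber is the pushforward of a bounded complex of coherent sheaves on some $\cX'_n$, and there are countably many of these up to isomorphism. By the localization sequence, $P \to K_0(X)_\Q$ also has countable kernel.

Let $P_0 \subset P$ be the span of the classes $\Phi_\cG([\cL] - 1)$, where $\cC$ is a model of a curve $C$, $\cL$ is a line bundle on $\cC$ which is trivial on $\cC_1$, and $\cG$ is a kernel on some $\cC \times \cX'$. We claim that $P/P_0$ is countable.

Cycles on $X_{\overline{F}}$ modulo algebraic equivalence form a countable group. So it suffices to show that the image of $P_0$ in $K_0(X)_\Q \cong \CH^*(X)_\Q$ contains every class which becomes algebraically trivial over $\overline{F}$. Such a class is a linear combination of classes $\gamma_*c_1(L)$. Here $C$ is a geometrically connected curve over a finite extension of $F$, $L$ is a line bundle of degree zero on $C$, and $\gamma \colon C \to X$ is a correspondence. Let $\cC$ be a regular model of $C$. A positive power of $L$ extends to a line bundle on $\cC$ of degree zero on every component of the special fiber. As $k$ is finite, a further power $\cL$ is trivial on $\cC_1$. Now extend $G(\gamma)$ by Lemma \ref{lem:extend} and apply it to $[\cL] - 1$. By Grothendieck--Riemann--Roch, the resulting element of $P_0$ maps to a nonzero multiple of $\gamma_*c_1(L)$. This proves the claim.

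Let $V$ be the kernel of $\HC_{-1}(X/F) \to \HC_{-3}(X/F)$. For $\cC$ and $\cL$ as in the definition of $P_0$, the class $[\cL] - 1$ lies in $\partial\HC_{-1}(C/F)$ by Proposition \ref{prop:beilinson}. Moreover, $\HC_{-3}(C/F) = 0$ by \eqref{eq:hc}. By naturality, $P_0$ maps into $\partial V \subset W$.

By hypothesis, the image of $\partial$ is contained in the image of $P$. The map
\[\HC_{-3}(X/F) \cong \HC_{-1}(X/F)/V \longrightarrow W/\partial V\]
thus has countable kernel, and its image is contained in that of the countable group $P/P_0$. So the $F$-vector space $\HC_{-3}(X/F)$ is countable, and hence zero. By \eqref{eq:hc}, $H^{2r+1}_{\dR}(X) = \Fil^r$ for all $r$. The theorem follows by Hodge symmetry.
\end{proof}

\begin{example}
Let $F$ be a finite extension of $\Q_p$, and let $\cX$ be any model of a smooth cubic hypersurface $X$ of dimension $d \le 9$. Then $K_0(\cX)_\Q \to K_0^{\cts}(\cX)_\Q$ is surjective if and only if $d \neq 7, 9$.

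For $d \le 4$, surjectivity is Theorem \ref{thm:gaga}. For $d = 5, 6, 8$, it follows from that theorem and Lemma \ref{lem:diagonal}, since $\CH_i(X_\Omega)_\Q \cong \Q$ for $i \le 1$ if $d \ge 5$, and for $i \le 2$ if $d \ge 8$; see \cite{Par94} and \cite{Otw99}. For $d = 7$ we have $h^{2,5} = 1$, and for $d = 9$ we have $h^{3,6} = 11$, so Theorem \ref{thm:converse} applies.
\end{example}

\begin{thebibliography}{AMMN22}

\bibitem[AMMN22]{AMMN22} B.~Antieau, A.~Mathew, M.~Morrow, and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022).

\bibitem[Ara09]{Ara09} D.~Arapura, \emph{Varieties with very little transcendental cohomology}, Motives and algebraic cycles, Fields Inst. Commun. \textbf{56} (2009).

\bibitem[Bei14]{Bei14} A.~Beilinson, \emph{Relative continuous $K$-theory and cyclic homology}, M\"unster J. Math. \textbf{7} (2014).

\bibitem[BO83]{BO83} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. \textbf{72} (1983).

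\bibitem[BLMP24]{BLMP24} F.~Binda, T.~Lundemo, A.~Merici, and D.~Park, \emph{Logarithmic TC via the infinite root stack and the Beilinson fiber square}, arXiv preprint (2024).

\bibitem[BLMP26]{BLMP26} F.~Binda, T.~Lundemo, A.~Merici, and D.~Park, \emph{On the $p$-adic deformation problem for the $K$-theory of semistable schemes}, arXiv:2601.14146.

\bibitem[BEK14a]{BEK14a} S.~Bloch, H.~Esnault, and M.~Kerz, \emph{$p$-adic deformation of algebraic cycle classes}, Invent. Math. \textbf{195} (2014).

\bibitem[BEK14b]{BEK14b} S.~Bloch, H.~Esnault, and M.~Kerz, \emph{Deformation of algebraic cycle classes in characteristic zero}, Algebr. Geom. \textbf{1} (2014).

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem[CMM21]{CMM21} D.~Clausen, A.~Mathew, and M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34} (2021).

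\bibitem[CM78]{CM78} A.~Conte and J.~P.~Murre, \emph{The Hodge conjecture for fourfolds admitting a covering by rational curves}, Math. Ann. \textbf{238} (1978).

\bibitem[Efi25]{Efi25} A.~I.~Efimov, \emph{Localizing invariants of inverse limits}, arXiv:2502.04123.

\bibitem[GH11]{GH11} T.~Geisser and L.~Hesselholt, \emph{On the relative and bi-relative algebraic $K$-theory of rings of finite characteristic}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[KST18]{KST18} M.~Kerz, F.~Strunk, and G.~Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. \textbf{211} (2018).

\bibitem[Kle68]{Kle68} S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland (1968).

\bibitem[Lat98]{Lat98} R.~Laterveer, \emph{Algebraic varieties with small Chow groups}, J. Math. Kyoto Univ. \textbf{38} (1998).

\bibitem[L\"ud19]{Lud19} M.~L\"uders, \emph{Algebraization for zero-cycles and the $p$-adic cycle class map}, Math. Res. Lett. \textbf{26} (2019).

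\bibitem[Otw99]{Otw99} A.~Otwinowska, \emph{Remarques sur les groupes de Chow des hypersurfaces de petit degr\'e}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999).

\bibitem[Par94]{Par94} K.~Paranjape, \emph{Cohomological and cycle-theoretic connectivity}, Ann. of Math. \textbf{139} (1994).

\bibitem[RG71]{RG71} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971).

\bibitem[Tan11]{Tan11} S.~G.~Tankeev, \emph{On the standard conjecture of Lefschetz type for complex projective threefolds II}, Izv. Math. \textbf{75} (2011).

\bibitem[Via13]{Via13} C.~Vial, \emph{Niveau and coniveau filtrations on cohomology groups and Chow groups}, Proc. Lond. Math. Soc. \textbf{106} (2013).

\bibitem[Wei97]{Wei97} C.~Weibel, \emph{The Hodge filtration and cyclic homology}, $K$-Theory \textbf{12} (1997).

\bibitem[Yam11]{Yam11} G.~Yamashita, \emph{The $p$-adic Lefschetz $(1,1)$ theorem in the semistable case, and the Picard number jumping locus}, Math. Res. Lett. \textbf{18} (2011).

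\end{thebibliography}

\end{document}
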